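\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Alg}{\mathrm{Alg}}
\begin{document}
\title[Rationality of monodromy groups]{Rationality of the $l$-adic and $p$-adic monodromy groups of abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
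\begin{abstract} We show that the $l$-adic and the crystalline Tate classes of an abelian variety over a finitely generated field of characteristic $p$ have a common $\Q$-structure, formed by the classes which specialise to algebraic cycles. Hence the $l$-adic and the overconvergent $p$-adic monodromy groups, with all their components, are cut out by the same cycles. There is no condition on $p$ or on the Newton polygon. The main step is to prove that Andr\'e's motivated cycles over $\overline{\mathbb F}_p$ have rational intersection numbers, independent of the cohomology theory. To pass from motivated to algebraic cycles we use the recent proof of the Tate conjecture for abelian varieties over finite fields.
\end{abstract}
\maketitle

\section{Introduction}

Fix a finite field $\mathbb F_q$ of characteristic $p$ with algebraic closure $k$, and a smooth, geometrically connected, quasi-projective variety $U$ over $\mathbb F_q$. In this paper $l$ runs through all prime numbers, including $p$. For $l\neq p$ we write $H_l$ for \'etale cohomology with coefficients in $\K_l=\Q_l$, and we write $H_p$ for crystalline cohomology with coefficients in $\K_p=\mathbb W(k)[\frac1p]$. A smooth projective morphism $X\to U$ with geometrically connected fibres gives rise to lisse sheaves $\mathcal H^j_l(X)$ for $l\neq p$, and to overconvergent $F$-isocrystals $\mathcal H^j_p(X)$ (see \cite{Am}), with fibre $H^j_l(X_x)$ at $x\in U(k)$. The Tate classes of $X$ form the $\Q_l$-vector spaces
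$$\mathcal T^r_l(X)=\mathrm{Hom}(\mathbf 1,\mathcal H^{2r}_l(X)(r)).$$
For an abelian scheme $A$ over a curve the isogeny theorems of Zarhin and Mori, and their $p$-adic version due to de Jong and P\'al (Theorem 1.1 of \cite{Pa}), show that the spaces $\mathcal T^1_l(A)$ all come from one vector space over $\Q$. Our first result gives this in every degree.
\begin{thm}\label{classes} Let $A$ be an abelian scheme over $U$. Let $\mathcal T^r(A)$ be the $\Q$-vector space of those $(t_l)\in\prod_l\mathcal T^r_l(A)$ such that for every $x\in U(k)$ there is a cycle on $A_x$, with rational coefficients, whose class is $t_l(x)$ for every $l$. Then the map
$$\mathcal T^r(A)\otimes_{\Q}\Q_l\longrightarrow\mathcal T^r_l(A)$$
is an isomorphism for every $l$.
\end{thm}
Let $G_l(A,x)\subseteq\GL(H^1_l(A_x))$ be the arithmetic monodromy group of $\mathcal H^1_l(A)$. For $l=p$ it is the base change to $\K_p$ of the group $\mathrm{Gr}(D^{\dagger}(A),x)$ of \cite{Pa}. Extending work of Chin \cite{Ch}, P\'al proved that when $U$ is a curve the identity components of these groups, with their representations, become isomorphic to a common model over the completions of some number field (Theorem 1.4 of \cite{Pa}). Later D'Addezio \cite{DA} treated bases of any dimension, and Drinfeld \cite{Dr} compared the disconnected groups over $\overline{\Q}$. Hui \cite{Hu} found a $\Q$-form of the identity components for $l\neq p$, and of the representations when they are absolutely irreducible, with partial results for $l=p$.

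These theorems provide abstract isomorphisms, one family at a time. They do not locate the monodromy groups with respect to the endomorphisms of $A_x$, or with respect to the monodromy groups of another family with the same fibre. In characteristic zero this is the role of singular cohomology and of the Mumford--Tate conjecture. Our main theorem supplies a substitute. For a number field $K$ and an embedding $\lambda:K\to\overline{\K}_l$ let $K_{\lambda}$ be the field generated by $\lambda(K)$ and $\K_l$.
\begin{thm}\label{groups} Let $B$ be an abelian variety over $k$, and let $K$ be a number field such that $\End(B)\otimes K$ is a product of matrix algebras over $K$. If $B$ is ordinary we also allow $K=\Q$. Then there are a $K$-vector space $V$ with an action of $\End(B)$ and equivariant isomorphisms
$$\iota_{\lambda}:V\otimes_KK_{\lambda}\longrightarrow H^1_l(B)\otimes_{\K_l}K_{\lambda},$$
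for all $l$ and $\lambda$, with the following property. For every $U$, every abelian scheme $A$ over $U$, every $x\in U(k)$ and every isomorphism $A_x\cong B$ there is a reductive subgroup $\mathcal G\subseteq\GL(V)$ over $K$ such that each $\iota_{\lambda}$ carries $\mathcal G\otimes_KK_{\lambda}$ onto $G_l(A,x)\otimes_{\K_l}K_{\lambda}$.
\end{thm}
Since the $\iota_{\lambda}$ depend only on $B$, it follows for example that the intersection of the monodromy groups of two families through $B$ is independent of $l$. We cannot always take $K=\Q$, as the endomorphisms of a supersingular elliptic curve do not act on $\Q^2$. In the ordinary case $V$ is the singular cohomology of the canonical lift, and we get the following
\begin{cor}\label{mt} Assume that $A$ is given by a map from $U$ to the ordinary locus of a Siegel modular variety of level prime to $p$. Let $S$ be the smallest special subvariety in characteristic zero whose closure contains the image of $U$. Then the generic Mumford--Tate group of $S$ becomes isomorphic to $G_l(A,x)^o$ over $\K_l$, compatibly with the tautological representations, for every $l$.
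\end{cor}
This is Jiang's Mumford--Tate conjecture in characteristic $p$, with the crystalline group taken over $\K_p$. He proved it in several cases, among them simple abelian varieties of prime dimension and most fourfolds \cite{Ji}; see \cite{BJ} for non-ordinary fourfolds.

We deduce these results from a theorem on arbitrary families $X\to U$ as above. The geometric monodromy group acts semi-simply on $H^j_l(X_x)$. So for $x,y\in U(k)$ there is a canonical map $\tau^{x,y}_l:H^j_l(X_x)\to H^j_l(X_y)$, which projects onto the invariants and then transports them to $y$. Following Andr\'e \cite{An1}, we call a family of maps indexed by $l$ motivated if it is built from algebraic cycles and inverses of hard Lefschetz isomorphisms, in the same way for every $l$ (see Definition \ref{motivated}).
\begin{thm}\label{transport} The family $\tau^{x,y}=(\tau_l^{x,y})$ is motivated.
\end{thm}
\begin{thm}\label{rational} Let $X$ be a smooth projective variety over $k$. The characteristic polynomial of a motivated endomorphism of $H^j_l(X)$ has rational coefficients and is independent of $l$.
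\end{thm}
Andr\'e proved a deformation principle for motivated cycles in characteristic $p$ in \cite{An2}, for one cohomology theory at a time, and over a field of coefficients which was not known to be $\Q$. Theorem \ref{rational} says that it is $\Q$, and its proof takes up most of the paper. We show that the ring $R$ of motivated intersection numbers, which is a ring of ad\`eles, contains so many square roots that it must be $\Q$.

Some of the tools have a long history. The use of Frobenius elements in a Lefschetz pencil goes back to Deligne \cite{De1}, Katz--Messing \cite{KM} and Gabber \cite{Ga}. Computing a discriminant from an isometry is a classical device of Zassenhaus. Our treatment of the determinant of cohomology by a sum map is modelled on the work of Deligne and Laumon on local constants and on the Tannakian theory of convolution.

Theorems \ref{classes} and \ref{groups} and Corollary \ref{mt} use the Hodge conjecture for CM abelian varieties, proved in the preprint \cite{OAI}. Theorems \ref{transport} and \ref{rational} do not. We do not prove that the classes in $\mathcal T^r(A)$ are algebraic on the generic fibre, which would be the full Tate conjecture for $A$.
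\begin{cont} The second section introduces the ring $R$. In the third we show that the discriminants of Lefschetz forms are rational up to squares in $R$. In the fourth we deduce the same for all elements of $R$ close to $1$ with respect to a suitable semi-norm. Theorem \ref{rational} is proved in the fifth section and Theorem \ref{transport} in the sixth. The last section contains the applications to abelian schemes.
\end{cont}

\section{Motivated classes}

\begin{notn} Until the end of Section \ref{descent} a variety is a smooth, projective, equidimensional $k$-scheme. Cycles and divisor classes have rational coefficients, and Tate twists are omitted. Each $H_l$ is a Weil cohomology theory. By \cite{De1} and \cite{KM} the weak and the hard Lefschetz theorems hold for each of them, the K\"unneth projectors are given by cycles which do not depend on $l$, and the characteristic polynomial of an algebraic correspondence on $H^i_l(X)$ is rational and independent of $l$.
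\end{notn}
\begin{defn}\label{motivated} A class on $X$ is an element of $\prod_lH^{2r}_l(X)$. It is algebraic if its components are the classes of one cycle. If $L$ is an ample class and $i\leq d=\dim X$, let $b_i$ be the hard Lefschetz isomorphism $L^{d-i}$ from degree $i$ to degree $2d-i$. We extend $b_i^{-1}$ by zero to the other degrees and consider it as a class on $X\times X$. A class is motivated if it can be obtained from algebraic classes and from the classes $b_i^{-1}$, for all $X$ and $L$, by sums, cup products, pull-backs and push-forwards.

Let $\mathbf C\subseteq\mathbf M$ be the rigid pseudo-abelian tensor categories of motives defined by the algebraic and by the motivated correspondences, respectively. Let $h(X)=\bigoplus_ih^i(X)$ be the motive of $X$ and put
$$R=\End_{\mathbf M}(\mathbf 1)\subseteq\prod_l\K_l.$$
\end{defn}
Identities between morphisms can be checked on realisations. An object has rank $r$ if all its realisations have dimension $r$. Summands of $h^i(X)$ in $\mathbf C$ have a rank. For an object with a rank whose degrees have the same parity, $\det$ denotes its top exterior power, with the sign rule which gives the usual determinant in every realisation. It is an invertible object. The Lefschetz decomposition $h(X)=\bigoplus L^ap^i(X)$ exists in $\mathbf M$, and so does the action of $\mathrm{SL}_2$ attached to $L$, whose lowering operator we denote by $\Lambda$ (see 1.4 of \cite{Kl}). For $i\leq d$ we set
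$$h_{\leq i}=h^i(X)\oplus h^{i-2}(X)\oplus\cdots,\qquad h_{\geq2d-i}=h^{2d-i}(X)\oplus h^{2d-i+2}(X)\oplus\cdots.$$
\begin{lemma}\label{adeles} The ring $R$ is contained in the ring $\mathbb A_f$ of finite ad\`eles of $\Q$.
\end{lemma}
\begin{proof} Motivated classes are fixed by the crystalline Frobenius, so the $p$-component of an element of $R$ lies in $\Q_p$. By Gabber \cite{Ga}, given $X$ and $L$, for almost all $l$ the group $H^*(X,\Z_l)$ is torsion-free and the maps $b_i$ are isomorphisms on it. So a motivated class is integral at almost all $l$.
\end{proof}
\begin{lemma}\label{normal} For every $a\in R$ there are a connected variety $X$ of some dimension $d$, an ample class $L$, an even number $n\leq d$ and algebraic classes $z,z'$ of degree $2d-n$ such that $Lz=Lz'=0$ and $a=\int_Xz\cdot b_n^{-1}(z')$.
\end{lemma}
\begin{proof} The element $a$ is a sum of terms, each the pairing of an algebraic class with an exterior product of classes $b_i^{-1}$ of connected varieties. By Cramer's rule $b_i^{-1}$ is the tensor product of $(\det b_i)^{-1}$ and a morphism of $\mathbf C$. So $a=f/g$, where $g:N\to N'$ is a tensor product of maps $\det b_i$, and $f:N\to N'$ is a morphism of $\mathbf C$. After multiplying $f$ and $g$ by further determinants we may assume that $g$ is a tensor product of maps of the form
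$$\det b_i\otimes\det b_{i-2}\otimes\cdots:\det h_{\leq i}\longrightarrow\det h_{\geq2d-i}.$$
If $h_{\leq i}\subseteq h(X)$ has rank $r$, the source and the target are dual summands of $h(X^r)$ in $\mathbf C$. The source is primitive, since $\Lambda$ is a nilpotent endomorphism of $h_{\leq i}$. So the hard Lefschetz map of $X^r$ acts on it as a rational multiple of the Weyl element of $\mathrm{SL}_2$. On each Lefschetz component of $h^j(X)$ this element is a non-zero rational multiple of $b_j$.

By taking a product we get a polarised variety $X_1$ such that $N$ and $N'$ are dual summands of $h(X_1)$, the summand $N$ is primitive, and $g$ is a rational multiple of the hard Lefschetz map. Consider $f$ and $g$ as algebraic classes $z$ and $z'$ in $N'\otimes N'\subseteq h(X_1^2)$. They are killed by the polarisation. The hard Lefschetz map of $X_1^2$ on $N\otimes N$ is a rational multiple of $g\otimes g$, so $\int z\cdot b_n^{-1}(z')$ is a non-zero rational multiple of $fg/g^2=a$. It remains to rescale $z$.
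\end{proof}

\section{Discriminants of Lefschetz forms}

\begin{defn} A quadratic object is an object $M$ of $\mathbf M$ of even degree which has a rank, together with a symmetric form $b$ inducing an isomorphism $M\cong M^{\vee}$ in $\mathbf M$. We say that it is rational if $\det b=c\cdot v\otimes v$ for some $c\in\Q^*$ and some $v:\det M\to\mathbf 1$ in $\mathbf M$. Such a $v$ is an isomorphism.
\end{defn}
\begin{lemma}\label{linear} Let $(M,b)$ be a quadratic object.
\begin{enumerate}
\item[$(a)$] If $M=M_1\perp M_2$ and two of these objects are rational, so is the third.
\item[$(b)$] If $M$ has an isotropic direct summand of half its rank, then it is rational.
\item[$(c)$] If $M$ has a skew-adjoint endomorphism $\phi$ with $\det\phi\in\Q^*$, then it is rational.
\item[$(d)$] If $M$ has rank one and is rational for both $b$ and $b'$, then $b'/b\in\Q^*R^{*2}$.
\end{enumerate}
\end{lemma}
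\begin{proof} Claims $(a)$ and $(d)$ are clear. In $(b)$ let $v$ be the determinant of the pairing between the summand and a complement. In $(c)$ let $v$ be the Pfaffian of the alternating form $b(\phi\,\cdot,\cdot)$.
\end{proof}
\begin{prop}\label{middle} If $X$ has even dimension $n$, then $h^n(X)$ with the intersection form is rational.
\end{prop}
\begin{proof} We use induction on $n$. The case $n=0$ is trivial, so let $n\geq2$ and let $X$ be connected.

\emph{Step 1: a fibration over an elliptic curve.} Choose a Lefschetz pencil of divisors of class $L$ (expos\'e XVII of \cite{SGA}), with base locus $X'$ and total space $\widetilde X\subset X\times\PP^1$. Since $h^n(\widetilde X)=h^n(X)\perp h^{n-2}(X')$, it is enough to treat $\widetilde X$. Let $E$ be the elliptic curve with $j$-invariant $0$ and let $\sigma$ be an automorphism of $E$ of order $3$. Identify $E/\sigma$ with $\PP^1$ in such a way that no branch point is a critical value of the pencil. Then $Y=\widetilde X\times_{\PP^1}E$ is a smooth ample divisor in $X\times E$; let $D$ be its class. The projection $f:Y\to E$ has finitely many critical points $c_1,\ldots,c_{\mu}$. As $n$ is even they are non-degenerate and tame, also for $p=2$, and the Euler characteristic of $Y$ is $\mu$. On the orthogonal complement of $h^n(\widetilde X)$ in $h^n(Y)$ the operator $\sigma-\sigma^{-1}$ is skew-adjoint with square $-3$. So by Lemma \ref{linear} it is enough to treat $Y$.

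Let $W_0=\Lambda h(X)$ and $W=W_0\otimes h(E)$. The form $\int_Xxx'L$ on $W_0$ is non-degenerate in $\mathbf M$. The form which $W$ inherits from $h(Y)$ is its tensor product with the intersection form of $E$, plus a term which pairs only $W_0\otimes h^0(E)$ with itself. Hence it is non-degenerate, and $h(Y)=W\perp M$. By weak Lefschetz and duality $M$ is concentrated in degree $n$, and its rank is $\mu$, as $W$ has Euler characteristic zero. In every realisation $W$ is a free $H^*(E)$-submodule. So $M$ is a submodule too, and is therefore killed by $H^1(E)$. The part of $W$ of degree $n$ is
$$\big(W_0^n\oplus W_0^{n-2}\otimes h^2(E)\big)\perp\big(W_0^{n-1}\otimes h^1(E)\big),$$
which is rational by parts $(b)$ and $(c)$ of Lemma \ref{linear}. It remains to show that $M$ is rational. We may assume that $\mu>0$, and then $\mu\geq3$.

\emph{Step 2: the sum map.} Let $Z=Y^{\mu}$, let $\nu=n\mu$, and let $\Sigma:Z\to E$ be the map $(y_j)\mapsto\sum f(y_j)$. Its critical points are the points all of whose coordinates are critical for $f$, and they are non-degenerate. Put $z_0=(c_1,\ldots,c_{\mu})$, $e=\Sigma(z_0)$ and $Z_0=\Sigma^{-1}(e)$. By blowing up the singular points $z$ of $Z_0$ we get a variety $\widetilde Z_0$ of dimension $\nu-1$, whose exceptional divisors $Q_z$ are smooth quadrics of even dimension $\nu-2$. The group $S_{\mu}$ acts on all this, and the superscript $\sgn$ will denote the part on which it acts by the sign character.

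A critical point $z$ outside the orbit of $z_0$ is fixed by a transposition. As $n$ is even, this transposition preserves a maximal isotropic subspace of the tangent space, and hence both rulings of the tangent cone. So it acts trivially on the middle cohomology of the projectivised tangent cone and on the group of vanishing cycles at $z$ (expos\'e XV of \cite{SGA}). Such points therefore contribute nothing to the sign parts.

Write $Q=Q_{z_0}$, let $\eta$ be its hyperplane class, and let $\delta$ be the difference of its two rulings, so that $\delta^2=\pm2$. The linear form $x\mapsto\int_Qx\eta^{\nu/2-1}$ on $h^{\nu-2}(\widetilde Z_0)^{\sgn}$ is non-zero on the algebraic class $\sum_s\sgn(s)[Q_{sz_0}]^{\nu/2-1}$. So its kernel $N$ is a direct summand in $\mathbf C$. Let
$$\alpha:N\to h^{\nu}(Z)^{\sgn},\qquad\beta:N\to\mathbf 1$$
be the push-forward, and the map given by $x|_Q=\beta(x)\delta$, respectively.

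Suppose that $Z_0$ is embedded as a divisor in a variety $Z'$, with normal class $D'$, and let $\rho:\widetilde Z_0\to Z'$ be the induced map. Then
\begin{equation}\label{excess}
\rho^*\rho_*x=\big(D'-2\textstyle\sum_zQ_z\big)x\qquad\text{for $x$ in $N$.}
\end{equation}
Indeed $\widetilde Z_0$ is a divisor with normal class $D'-2\sum Q_z$ in the blow-up of $Z'$ at the points $z$. The push-forward of $x$ to this blow-up restricts to zero on the exceptional divisors, by the definition of $N$, so it is the pull-back of $\rho_*x$. Now use the self-intersection formula. For $Z'=Z$ we have $D'=0$, and we get
\begin{equation}\label{isotropic}
\textstyle\int_Z\alpha(x)^2=c\,\beta(x)^2,\qquad c=\pm4\cdot\mu!.
\end{equation}

\emph{Step 3: the map $(\alpha,\beta)$ has a left inverse in $\mathbf M$.} Forgetting the $E$-coordinate of the $j$-th factor gives a map $Z\to Y^{\mu-1}\times X$. It embeds $Z_0$ as the inverse image of $Y$ under the map to $X\times E$ which recovers this coordinate as $e-\sum_{i\neq j}f(y_i)$. The normal class is the pull-back $D_j$ of $D$ from the $j$-th factor. By (\ref{excess}) multiplication by $D_j-2\sum Q_z$ on $N$ factors through $\alpha$. Multiplication by $\sum Q_z$ factors through $\beta$. For large $m$ the class $m\sum D_j-\sum Q_z$ is ample, and multiplication by it is invertible on $h^{\nu-2}(\widetilde Z_0)$ in $\mathbf M$. The claim follows.

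\emph{Step 4: the $l$-adic realisation of $\beta$ is non-zero for $l\neq p$.} By Step 2 and the Picard--Lefschetz formula the sheaf $\mathcal W=(R^{\nu-1}\Sigma_*\overline{\Q}_l)^{\sgn}$ is lisse on $E-\{e\}$, and its local monodromy $T$ at $e$ is tame, with $T-1$ of rank at most one. By Grothendieck's description of the tame fundamental group its monodromy group is topologically generated by two elements $g_1,g_2$ with commutator $T$. Moreover $\mathcal W$ is semi-simple, by 3.4.1 of \cite{De1}.

Consider an irreducible summand, and an eigenvalue $t$ of $g_1$ on it. Since $g_1g_2-g_2g_1$ has rank at most one, either the kernel or the image of $g_1-t$ is stable under $g_2$; this is Laffey's lemma. So $g_1$ is a scalar on the summand. Hence $T=1$, and $\mathcal W|_{E-\{e\}}$ extends to a lisse sheaf on $E$, which is pure of weight $\nu-1$ by 1.8.10 of \cite{De1}. There are no vanishing cycles in degree $\nu-2$, so $H^{\nu-1}_l(Z_0)^{\sgn}$ injects into its stalk at $e$. In the exact sequence
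$$H^{\nu-2}_l(\widetilde Z_0)^{\sgn}\longrightarrow H^{\nu-2}_l(Q)\longrightarrow H^{\nu-1}_l(Z_0)^{\sgn}$$
the second map therefore vanishes for reasons of weight. So $\delta$ lifts, as required.

\emph{Step 5: conclusion.} The decomposition $h(Y)=W\perp M$ gives
$$h(Z)^{\sgn}=\det M\perp W'.$$
In every realisation this is a decomposition of modules over the Hopf algebra $H^*(E)$, acting through $\Sigma$. The module $W'$ is a summand of a sum of tensor products with a free factor, so it is free. Let $o$ be the class of a point of $E$. The elements of $W'$ of degree $\nu$ killed by $H^1(E)$ form the space $O=o\cdot W'^{\,\nu-2}$. Its dimension is determined by the Poincar\'e polynomial of $W'$, so it does not depend on $l$.

By Step 3 the image $J$ of $(\alpha,\beta)$ is a direct summand of $h^{\nu}(Z)^{\sgn}\oplus\mathbf 1$ isomorphic to $N$. In every realisation we have
$$O\subseteq J\subseteq O\oplus\det M\oplus\mathbf 1.$$
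The first inclusion is seen by restricting classes from $Z$, and the second holds because $\Sigma$ is constant on $\widetilde Z_0$. So the projection onto $\det M\oplus\mathbf 1$ preserves $J$, and cuts out a direct summand $J_0$ of $\det M\oplus\mathbf 1$ whose dimension is independent of $l$. It is non-zero by Step 4, and it is isotropic in the plane $\det M\perp\langle-c\rangle$ by (\ref{isotropic}). By parts $(a)$ and $(b)$ of Lemma \ref{linear} the line $\det M$ is rational, and hence so is $M$.
\end{proof}
\begin{thm}\label{disc} Let $L$ be an ample class on a variety $X$ of dimension $d$, and let $n\leq d$ be even. Then $h^n(X)$ and $p^n(X)$ are rational for the form $\int_Xxx'L^{d-n}$.
\end{thm}
\begin{proof} As $h^n=p^n\perp Lh^{n-2}$ we only need to treat $h^n(X)$. We may assume that $X$ is connected and $0<n<d$. By passing to a complete intersection and using weak Lefschetz we may assume that $d=n+1$. Blowing up a point, with exceptional divisor $P$, and replacing $L$ by $mL-P$ for large $m$ rescales the form and adds a rational line to it. So we may also assume that $h^n(X)$ has even rank, and that $L$ is very ample.

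Let $Y$ be a smooth divisor of class $mL$, where $m$ is large and even. Then $h^n(Y)=h^n(X)\perp M$, where $M$ is the vanishing part. The Euler characteristic $\int_XmL\,c(X)/(1+mL)$ of $Y$ is even, so $M$ has even rank. By Proposition \ref{middle} it is enough to find one $Y$ such that $M$ is rational.

Fix $l\neq p$. By 4.4.1 and 4.4.9 of \cite{De1} the geometric monodromy group of $M$ in a generic pencil is either open in the orthogonal group, or the Weyl group of an irreducible root system of type $A$, $D$ or $E$. As the rank is even, this group has an element without the eigenvalues $\pm1$. (For types $A$ and $E$ take a Coxeter element, and for type $D$ take a product of two negative cycles of even length.) By the Chebotar\"ev theorem for the family of all smooth divisors there is a $Y$, defined over a finite field, whose Frobenius $\Phi$ on $M(n/2)$ has the same property. The map $\Phi$ is an algebraic isometry, and its characteristic polynomial on $M$ is rational and independent of $l$. Now apply Lemma \ref{linear}$(c)$ to $\Phi-\Phi^{-1}$.
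\end{proof}
Let $\Gamma$ be a product of symmetric groups acting on $X$, and let $\rho$ be an irreducible representation of $\Gamma$ over $\Q$, with an invariant inner product. We write $h^i_{\rho}(X)=(h^i(X)\otimes\rho)^{\Gamma}$, and we define $p^i_{\rho}(X)$ similarly.
\begin{cor}\label{equivariant} If $L$ is $\Gamma$-invariant and $n\leq d$ is even, then $p^n_{\rho}(X)$ is rational.
\end{cor}
\begin{proof} By Proposition 15 of \cite{Se} there is a smooth complete intersection $S$ of dimension greater than $n$ with a free linear action of $\Gamma$. Let $\eta$ be its hyperplane class. For a subgroup $\Gamma'$ polarise the variety $(X\times S)/\Gamma'$ by $L+\eta$. Its motive in degree $n$ is the orthogonal sum of the objects $p^i(X)^{\Gamma'}\otimes V_i$ for even $i\leq n$, where $V_i$ is a quadratic space over $\Q$ with basis the monomials $L^a\eta^b$ of degree $n-i$. Since $\dim V_n=1$, Theorem \ref{disc} and induction on $n$ show that
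$$p^n(X)^{\Gamma'}=\bigoplus_{\rho}p^n_{\rho}(X)\otimes\rho^{\Gamma'}$$
is rational. This sum is orthogonal, and when $\Gamma'$ runs through the Young subgroups the matrix $(\dim\rho^{\Gamma'})$ is unitriangular. So each $p^n_{\rho}(X)$ is rational.
\end{proof}

\section{A semi-norm on the ring of motivated numbers}

\begin{defn} A model is a triple $(X,\Gamma,\rho)$ as above such that the first non-zero object $N=h^n_{\rho}(X)$ has rank one and even degree. We call $N$ the line of the model. For an invariant cycle class $\beta$ on $X$, not necessarily homogeneous, let $[\beta]$ be the form $\int_Xxx'\beta$ on $N$. It depends only on the component of $\beta$ of codimension $\dim X-n$. If $L$ is invariant and ample, then $(N,[\exp L])$ is a rational quadratic object by Corollary \ref{equivariant}. A product of models is a model, and $[\beta\boxtimes\beta']=[\beta]\otimes[\beta']$.
\end{defn}
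\begin{prop}\label{ratio} Every element of $R$ has the form $[\beta]/[\exp L]$ for some model.
\end{prop}
\begin{proof} These ratios form a $\Q$-subalgebra $R_0$ of $R$, as we see by taking products of models. Let $a\in R$, and let $X,L,n,z,z'$ be as in Lemma \ref{normal}. We may assume that $n>0$. Let $o$ be the class of a point and put
$$u=\exp L+\epsilon_0o+\epsilon_1z+\epsilon_2z',$$
where the $\epsilon_j$ are variables. We compute in any realisation $H=H_l^*(X)$; all constants below will be independent of $l$. For an endomorphism $g$ of $H$ preserving parity, let $A_i(g)$ be its block from $h_{\leq i}$ to $h_{\geq2d-i}$. We let classes act by multiplication.

We need the following remark. If $\psi$ is a non-zero polynomial of degree at most $s$, then at most $s$ Taylor coefficients of $\psi(t)\exp t$ vanish. Indeed $m!$ times the $m$-th coefficient is a non-zero polynomial in $m$ of degree at most $s$. By the Lefschetz decomposition it follows that $A_i(\exp L)$ is invertible. Put
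$$\delta_i=\det\big(A_i(\exp L)^{-1}A_i(u)\big).$$

We claim that $\log\delta_i$ has coefficients in $R_0$ for $i\leq n$, and we prove this by induction on $i$. Build a Young diagram as follows. For $j=i,i-1,\ldots,0$ choose an even number $k_j$ larger than the number of boxes so far. If $j$ is even put $\dim H^j$ rows of length $k_j$ on top of the diagram, and if $j$ is odd put $\dim H^j$ columns of length $k_j$ on its left. Let $\rho$ be the corresponding representation of $S_m$, where $m$ is the number of boxes. The realisation of $h_{\rho}(X^m)$ is the Schur functor of the super vector space $H$.

Order a homogeneous basis of $H$ by degree. By Pieri's rule the weights of this Schur functor are given by the tableaux with weakly increasing rows and columns, in which even letters are not repeated in a column and odd letters are not repeated in a row. By induction on $j$ every letter in the $j$-th rectangle has degree at least $j$, and there is exactly one tableau for which equality holds everywhere. So $(X^m,S_m,\rho)$ is a model, and $\prod_j\GL(H^j)$ acts on its line by $\prod_j\det_j^{k_j}$.

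Let $G=\GL(H^{\mathrm{even}})\times\GL(H^{\mathrm{odd}})$, and let $P\subseteq G$ be the parabolic subgroup of the elements which do not raise the degree. Let $x$ span the line of the model. The two functions
$$g\mapsto\textstyle\int x\cdot g(x)\qquad\text{and}\qquad g\mapsto\prod_{j\leq i}\det A_j(g)^{k_j-k_{j+2}},$$
where $k_j=0$ for $j>i$, transform by the same character of $P\times P$. This group has a dense orbit on $G$, so they are proportional. Therefore
$$[u^{\boxtimes m}]/[(\exp L)^{\boxtimes m}]=\prod_{j\leq i}\delta_j^{k_j-k_{j+2}}.$$
The left side has coefficients in $R_0$. Since $k_i>0$, the claim follows by taking logarithms.

Let $A=A_n(\exp L)$. The coefficient of $\epsilon_0\epsilon_1\epsilon_2$ in $\log\delta_n$ is the component of degree zero of $A^{-1}zA^{-1}z'A^{-1}(o)$, plus the same with $z$ and $z'$ exchanged. The class $A^{-1}(o)$ is a rational polynomial $\psi(L)$ of degree at most $n/2$, such that $\psi(t)\exp t$ has vanishing coefficients in the degrees $d-n/2,\ldots,d-1$. Its constant term $c$ is non-zero, since otherwise $\psi(t)/t$ would contradict the remark above. As $Lz'=0$, we have $z'A^{-1}(o)=cz'$ and $A^{-1}(z')=(d-n)!\,b_n^{-1}(z')$. So the coefficient is $2(d-n)!\,c^2a$, and $a\in R_0$.
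\end{proof}
\begin{defn} Let $X$ be a model with line $N$. A tower is a variety $Y$ obtained from $X\times\PP^1$ by repeatedly taking projective bundles of equivariant vector bundles, together with an invariant ample class $D$. Let $\pi:Y\to\PP^1$ be the projection and let $F$ be the class of a point of $\PP^1$. Both $Y$ and the fibres of $\pi$ are models with line $N$. For $x,x'$ in $N$ we can write
\begin{equation}\label{slope}
\pi_*(xx'\exp D)=g(x,x')(1+rF),
\end{equation}
where $g$ and $rg$ are the forms $[\exp D]$ of a fibre and of $Y$, respectively. We call $r\in R$ the slope of the tower. Let $\mathcal P\subseteq R$ be the set of all slopes.
\end{defn}
\begin{lemma}\label{cone} The set $\mathcal P$ contains $1$, it is closed under addition and under multiplication by positive rational numbers, and $\mathcal P\subseteq\Q^*R^{*2}$.
\end{lemma}
\begin{proof} The tower $(\PP^1,F)$ has slope $1$, and rescaling $D$ rescales the slope. The fibre product of two towers over $\PP^1$, with the sum of the ample classes, is a tower. The left side of (\ref{slope}) is multiplicative under this operation, so the slopes add. The last claim is Lemma \ref{linear}$(d)$.
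\end{proof}
\begin{defn} For $a\in R$ let $\|a\|$ be the infimum of the positive rational numbers $C$ such that both $C+a$ and $C-a$ lie in $\mathcal P$. A subset of $R$ is tame if its elements can be written as $c[\beta]/[\exp L]$, where the model and $\beta$ are fixed, $c$ ranges over a bounded subset of $\Q$, and $L$ ranges over the convex hull of finitely many invariant ample classes.
\end{defn}
By Proposition \ref{ratio} every set with one element is tame. The set of products of elements of two tame sets is tame.
\begin{lemma}\label{tame} The function $\|\cdot\|$ is a semi-norm on the $\Q$-vector space $R$, and it is bounded on tame sets. If $\|a\|<1$, then $1+a\in\Q^*R^{*2}$.
\end{lemma}
\begin{proof} By Lemma \ref{cone} we only need to bound $\|[\beta]/[\exp L]\|$ for $L$ in a convex hull as above. We may assume that $\beta$ has pure codimension $e=\dim X-n$. There is a class in $K_0(X\times\PP^1)$ whose Chern character is a non-zero multiple of $\beta F$, with either sign prescribed. On a projective variety every class in $K_0$ is the difference of a vector bundle and a trivial bundle. Indeed a vector bundle is a quotient of a sum of copies of some $\mathcal O(-m)$, and this line bundle is a sub-bundle of a trivial one. By summing the translates under $\Gamma$ we get an equivariant vector bundle $\mathcal E$ with total Segre class $1+c\beta F$, where $c\neq0$ has the sign we wish.

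Let $\xi$ be the relatively ample tautological class on $\PP(\mathcal E)$, and choose $m>0$ such that $D=\xi+mL+mF$ is ample for all the $L$ under consideration. The push-forward of $\exp D$ to $X\times\PP^1$ is $(c_0+c_1\beta F)\exp(mL+mF)$, where $c_0>0$ and $c_1$ has the sign of $c$. So the slope of this tower is
$$m+\frac{c_1}{c_0m^e}\cdot\frac{[\beta]}{[\exp L]}.$$
The constants do not depend on $L$, and the claim follows.
\end{proof}
We do not know a priori that the semi-norm is submultiplicative. The following substitute is proved by the usual resolvent argument of spectral theory.
\begin{prop}\label{growth} For every $a\in R$ there is a $C>0$ such that for every $b\in R$ the sequence $C^{-j}\|ba^j\|$ is bounded.
\end{prop}
\begin{proof} Choose a rational $C_1>0$ and towers $(Y_j,D_j)$ whose slopes $r_1,\ldots,r_4$ are $C_1\pm a$ and $C_1\pm a^2$. Equip their fibre product with the class $\sum u_jD_j$, where $u_j\in[\frac12,\frac32]$ is rational. By (\ref{slope}) we have
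$$\frac1{\sum u_jr_j}=\prod u_j^{e_j}\cdot\frac{[F\exp\sum D_j]}{[\exp\sum u_jD_j]}$$
for some fixed integers $e_j$. Hence the elements $(1+sa+s'a^2)^{-1}$, for rational $s,s'$ of absolute value at most $1/(4C_1)$, exist and form a tame set. So there is a $\delta>0$ such that $1-ta$ is invertible in $R\otimes\Q(i)$ for all $t\in\Q(i)$ with $|t|\leq\delta$, and the inverses of the elements $(1-ta)(1-\overline ta)$ form a tame set.

Let $\phi:R\to\mathbb R$ be a $\Q$-linear map with $|\phi|\leq\|\cdot\|$, extend it to $R\otimes\Q(i)\to\mathbb C$, and put $\psi(t)=\phi(b/(1-ta))$. The divided differences of $\psi$ of order $j$ are
$$\phi\big(ba^j(1-t_0a)^{-1}\cdots(1-t_ja)^{-1}\big).$$
For each $j\geq0$ these expressions are bounded, independently of $\phi$ and of $t_0,\ldots,t_j$, by Lemma \ref{tame}. The case $j=1$ shows that $\psi$ extends continuously to the disc $|t|\leq\delta$, and the case $j=2$ shows that the extension is holomorphic inside. Its Taylor coefficients at $0$ are $\phi(ba^j)$, since the remainder of order $j$ is $t^j\phi(ba^j/(1-ta))$. By Cauchy's inequality $\delta^j|\phi(ba^j)|$ is bounded independently of $j$ and $\phi$. The claim follows from the Hahn--Banach theorem, with $C=1/\delta$.
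\end{proof}

\section{Rationality of motivated numbers}\label{descent}

\begin{notn} Let $\T$ be the torus over $\Q$ of the elements of norm one in $\Q(i)$. We say that $a\in R$ is small if $1+a^2\in R^*$ and the sequence $2^j\|ba^j\|$ is bounded for every $b\in R$. By Lemma \ref{tame} and Proposition \ref{growth}, for every $a\in R$ the element $ta$ is small for all rational $t$ near $0$. For small $a$ put
$$\kappa(a)=\frac{1+ia}{1-ia}\in\T(R).$$
\end{notn}
\begin{lemma}\label{roots} If $a$ is small, then $\kappa(a)\in\T(\Q)\T(R)^n$ for every power $n$ of $2$.
\end{lemma}
\begin{proof} Assume that $\kappa(a)=cw^n$ with $c\in\T(\Q)$ and $w\in\T(R)$. We will show that $w\in\T(\Q)\T(R)^2$. As $\T(\Q)$ is dense in the circle, we may multiply $w$ by an element of $\T(\Q)$ and assume that $(-1)^nc$ has negative real part.

Let $A_0=\Q[x,(1+x^2)^{-1}]$, and let $A_1$ be the ring of functions on the closed subscheme of $\mathrm{Spec}(A_0)\times\T$ given by $c\omega^n=\kappa(x)$, where $\omega$ is the coordinate on $\T$. It is finite and \'etale over $A_0$, so it has a basis $e_1,\ldots,e_n$. The point $(a,w)$ gives a homomorphism $A_1\to R$. Put $r=(1+\omega)(1+\overline{\omega})\in A_1$.

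Let $\mathcal O\supset A_0$ be the ring of real power series converging on the open unit disc, with the submultiplicative norm $|\sum c_jx^j|=\sum|c_j|2^{-j}$. The equation $c\omega^n=\kappa(x)$ has the $n$ solutions $\omega=\exp(2i\theta_j)$ in $\T(\mathcal O)$, where each $\theta_j$ is the sum of $\frac1n\arctan x$ and a real constant. So $A_1\otimes_{A_0}\mathcal O\cong\mathcal O^n$, and the components of $r$ are $(2\cos\theta_j)^2$. At a zero of $\cos\theta_j$ we would have $\kappa(x)=(-1)^nc$. This is impossible, as $\kappa$ has positive real part on the disc. So $r^{-1}=(\sum f_je_j)^2$ for some $f_j\in\mathcal O$.

Approximate the $f_j$ by polynomials $P_j\in\Q[x]$ and put $P=\sum P_je_j$. Then
$$rP^2-1=\sum_jQ_j(x)\frac{e_j}{(1+x^2)^m},$$
where $m$ is fixed and the polynomials $Q_j\in\Q[x]$ have arbitrarily small norm. Since $a$ is small, the image of this element in $R$ has semi-norm less than $1$ if the approximation is good enough. By Lemma \ref{tame} we get
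$$(1+w)(1+\overline w)=ds^2\qquad\text{for some }d\in\Q^*,\ s\in R^*.$$
Put $v=(1+w)/s$. Then $v\overline v=d$ and $v/\overline v=w$. By Lemma \ref{adeles} the number $d$ is a local norm from $\Q(i)$ at every finite prime. By Hilbert reciprocity and Hasse's norm theorem $d=\gamma\overline{\gamma}$ for some $\gamma\in\Q(i)$. Hence $v/\gamma\in\T(R)$ and $w=(\gamma/\overline{\gamma})(v/\gamma)^2$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{rational}] The traces of the powers of a motivated endomorphism lie in $R$, so we need to show that $R=\Q$. Let $\mathcal K=\prod_l\mathcal K_l$ be the maximal compact subgroup of $\T(\mathbb A_f)$. Since $\Z[i]$ is a principal ideal domain we have $\T(\mathbb A_f)=\T(\Q)\mathcal K$, and $\T(\Q)\cap\mathcal K=\mu_4$. Let $a$ be small, and write $\kappa(a)=cu$ with $c\in\T(\Q)$ and $u\in\mathcal K$. By Lemmas \ref{adeles} and \ref{roots} we have $u\in\mu_4\mathcal K^n$ for every power $n$ of $2$. After changing $c$ by a root of unity we may therefore assume that $u\in\mathcal K^n$ for all such $n$. Since $\mathcal K_2$ is a pro-$2$ group, we get $u_2=1$. So the $2$-adic component $a_2$ is rational. By rescaling, this holds for every $a\in R$.

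It remains to show that $a_2=0$ implies $a=0$. Apply the above to $ta$, where $t$ is rational and near $0$. Now $c=1$, so $\kappa(ta_l)$ lies in the closed subgroup $\bigcap_n\mathcal K_l^n$ of $\mathcal K_l$, which has no element of order $2$. These numbers $t$ are dense in $\Q_l$. If $a_l\neq0$, then $\kappa(ta_l)$ converges to $-1$ as $t$ tends to infinity $l$-adically, which is a contradiction.
\end{proof}

\section{Parallel transport}

\begin{notn} Let $X\to U$ be as in the introduction. The objects $\mathcal H^j_l(X)$ are pure and form a compatible system. They are geometrically semi-simple, by 3.4.1 of \cite{De1} and Theorem 4.3.1 of \cite{AC}. So $H^j_l(X_x)=I_{l,x}\oplus I'_{l,x}$, where $I_{l,x}$ consists of the invariants of the geometric monodromy group, and $I'_{l,x}$ is the sum of its other isotypic components. The dimension of $I_{l,x}$ is independent of $l$, because it can be read off from the poles of the $L$-function of the dual (see Proposition 8.20 of \cite{Pa} for curves, and \cite{DA} in general).
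\end{notn}
\begin{proof}[Proof of Theorem \ref{transport}] We may replace $\mathbb F_q$ by a finite extension. Fix a prime $l_0\neq p$. The image of the geometric fundamental group in $\GL(H^j_{l_0}(X_x))$ has open Frattini subgroup. So by Bertini's theorem there is a smooth curve through $x$ and $y$ with the same geometric $l_0$-adic monodromy. By comparing dimensions we see that restriction to this curve does not change $I_{l,x}$ or $I'_{l,x}$ for any $l$. So we may assume that $U$ is a curve.

Let $C$ be the smooth compactification of $U_k$, and let $\overline X\to C$ be a projective compactification of $X_k$. By \cite{dJ} there is an alteration $\phi:Z\to\overline X$ with $Z$ smooth and projective. The graph of $\phi$ is a cycle on $Z\times X_k$, and its restriction to $Z\times X_x$ gives algebraic correspondences
$$u_x:h^j(Z)\longrightarrow h^j(X_x),\qquad v_x:h^j(X_x)\longrightarrow h^{j+2}(Z).$$
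They are the fibres at $x$ of morphisms between $\mathcal H^j_l(X)$ and constant objects. For $l=p$ these are a priori morphisms of convergent $F$-isocrystals, and they are overconvergent by Kedlaya's full faithfulness theorem \cite{Ke}. Hence for all $x,y$ we have
\begin{equation}\label{horizontal}
u_y=\tau^{x,y}u_x,\qquad v_x=v_y\tau^{x,y}.
\end{equation}

We claim that there is a motivated $\gamma:h^{j+2}(Z)\to h^j(Z)$ such that $\Theta=u_x\gamma v_x$ is invertible on $I_{l_0,x}$. The theorem follows from this. Indeed by (\ref{horizontal}) the map $\Theta$ kills $I'_{l,x}$ and has image in $I_{l,x}$, for every $l$. By Theorem \ref{rational} its characteristic polynomial on $I_{l,x}$ is rational and independent of $l$, so it has non-zero constant term. Therefore $\Theta Q(\Theta)=\tau^{x,x}$ for some $Q\in\Q[t]$, and $\tau^{x,y}=u_y\gamma v_xQ(\Theta)$.

In order to prove the claim we work with $l_0$-adic cohomology. Let $f:Z\to C$ be the projection. By the decomposition theorem \cite{BBD} we have $Rf_*\Q_{l_0}[\dim Z]\cong\bigoplus_b\mathcal F_b[-b]$, with semi-simple perverse sheaves $\mathcal F_b$. This gives a bigrading of $H^*(Z)$ by the groups $H^a(C,\mathcal F_b)$, where $|a|\leq1$. The class $F$ of a fibre has bidegree $(2,0)$, and it maps $H^{-1}$ isomorphically onto $H^1$. An ample class acts as $L=L_0+L_1+L_2$, where $L_i$ has bidegree $(i,2-i)$. By the relative hard Lefschetz theorem $L_0$ and $F$ are the raising operators of commuting actions of $\mathfrak{sl}_2$.

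Conjugation by the operator $t^a$ turns $L+t^{-2}F$ into $L_0+F+tL_1+t^2L_2$. The lowering operator $\Lambda_t$ of the latter is a rational function of $t$, regular at $0$, and $F\Lambda_0$ is the identity on the image of $F$. So for a suitable $t\in\Q^*$ the lowering operator $\Lambda$ of the ample class $L+t^{-2}F$ has the property that $F\Lambda$ is invertible on the image of $F$. By Theorem \ref{rational} its inverse there is $Q'(F\Lambda)$ for some $Q'\in\Q[t]$. Then $\gamma=\Lambda Q'(F\Lambda)$ is motivated, and $F\gamma F=F$.

Let $c\in U(k)$ be a point near which $Rf_*\Q_{l_0}$ is lisse. Then $F=v'u'$, where $u'$ is the restriction to the stalk at $c$ and $v'$ is the Gysin map. The image of $u'$ consists of the monodromy invariants, and $v'$ is injective on them. So $u'\gamma v'$ is the identity on the invariants. Since $u_c=\phi_*u'$ and $v_c=v'\phi^*$, the map $u_c\gamma v_c$ is multiplication by $\deg\phi$ on $I_{l_0,c}$. By (\ref{horizontal}) the same holds at $x$.
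\end{proof}

\section{Independence results for abelian schemes}

We will use the following result. The first claim is the main theorem of \cite{OAI}, and it implies the second by Theorem 7.1 of \cite{Mi}.
\begin{thm}[OpenAI, Milne]\label{tate} Every Hodge class on a complex abelian variety of CM type is algebraic. For an abelian variety $B$ over $k$, the rank of the group of cycles of codimension $r$ modulo numerical equivalence is the dimension of the subspace of $H^{2r}_l(B)(r)$ fixed by some power of the Frobenius endomorphism.
\end{thm}
This dimension is the same for every $l$, including $p$. Let $\Alg^r(B)$ be the $\Q$-vector space of algebraic classes of codimension $r$ in the sense of Definition \ref{motivated}.
\begin{cor}\label{algebraic} The space $\Alg^r(B)\otimes\K_l$ maps isomorphically onto the subspace above for every $l$, and every motivated class on $B$ is algebraic.
\end{cor}
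\begin{proof} Choose cycles $z_i$ and $z_i'$ which form dual bases modulo numerical equivalence. By Theorem \ref{tate} the $z_i$ form a basis of the subspace in question, for every $l$. A motivated class $t$ lies in this subspace, so $t=\sum(t\cdot z_i')z_i$. The coefficients lie in $R=\Q$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{classes}] By Theorem \ref{transport} and Corollary \ref{algebraic}, applied to $A_x\times A_y$, the correspondences $\tau^{x,y}$ are algebraic. So it is enough to check the condition defining $\mathcal T^r(A)$ at one point $x$. Let $y$ be the image of $x$ under the $k$-linear $q$-power Frobenius of $U_k$. The corresponding Frobenius of $A_k$ restricts to a map $\mathrm{Fr}:A_x\to A_y$. The algebraic correspondence $\Phi=q^{-r}\mathrm{Fr}^*\tau^{x,y}$ of $H^{2r}_l(A_x)$ kills $I'_{l,x}$, and on $I_{l,x}$ it is the Frobenius acting on the geometric sections of $\mathcal H^{2r}_l(A)(r)$. Therefore the kernel of $\Phi-1$ is $\mathcal T^r_l(A)\otimes_{\Q_l}\K_l$.

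This space lies in $\Alg^r(A_x)\otimes\K_l$ by Corollary \ref{algebraic}. So it is $\mathcal T\otimes\K_l$, where $\mathcal T$ is the kernel of $\Phi-1$ on $\Alg^r(A_x)$. We get that $\mathcal T^r_l(A)=\mathcal T\otimes\Q_l$; for $l=p$ take the invariants of the crystalline Frobenius. In particular $\mathcal T=\mathcal T^r(A)$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{groups}] By a tensor we mean an element of $h^1(B)^{\otimes m}\otimes h^1(B)^{\vee\otimes m}$, for some $m$. This object is a K\"unneth component of $h(B^{2m})$. The groups $G_l(A,x)$ are reductive, by the theorem of Zarhin and Mori for $l\neq p$, and by Proposition 4.9 of \cite{Pa} for $l=p$. So each of them is the stabiliser of its invariants in the mixed tensor spaces (Proposition 3.1 of \cite{De2}). For reasons of weight these invariants are tensors in our sense. By Theorem \ref{classes}, applied to the powers of $A$, there is a set of algebraic tensors whose stabiliser is $G_l(A,x)$ for every $l$. So it is enough to find $V$ and $\iota_{\lambda}$ such that every algebraic tensor of $B$ comes from a tensor of $V$ independent of $\lambda$. This includes the endomorphisms of $B$.

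Assume first that $\End(B)\otimes K$ is a product of matrix algebras, and let $g=\dim B$. By Tate's theorem $B$ is of CM type. So with coefficients in $K$ we have $h^1(B)=N_1\oplus\cdots\oplus N_{2g}$, where $N_i$ has rank one, and the Frobenius of a model over a large finite field acts on $N_i$ by some $\alpha_i\in K^*$. Let $\Xi$ be the group of those $m\in\Z^{2g}$ for which $\prod\alpha_i^{m_i}$ is a root of unity. By Corollary \ref{algebraic} the algebraic classes with coefficients in $K$ in $\bigotimes N_i^{\otimes m_i}$ vanish if $m\notin\Xi$. If $m\in\Xi$ they form a line which spans every realisation.

Since $\Xi$ is a direct summand of $\Z^{2g}$, we can choose generators $e_{i,\lambda}$ of the realisations of the $N_i$ such that the family $(\bigotimes_ie_{i,\lambda}^{m_i})_{\lambda}$ is algebraic for all $m$ in a basis of $\Xi$. Then it is algebraic for every $m\in\Xi$. The families $(e_{i,\lambda}\otimes e^{\vee}_{i,\lambda})_{\lambda}$ are algebraic too. So every algebraic tensor has coordinates in $K$, independent of $\lambda$, with respect to these bases, and we may take $V=K^{2g}$.

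Now let $B$ be ordinary, with canonical lift $\widetilde B$. Fix an embedding $\K_p\subset\mathbb C$ and put $V=H^1(\widetilde B(\mathbb C),\Q)$. For $l\neq p$ let $\iota_l$ be the comparison isomorphism. The variety $\widetilde B$ is of CM type, so by Theorem \ref{tate} the Hodge tensors of $V$ specialise to algebraic tensors of $B$. The Frobenius endomorphism lifts to $\widetilde B$. The tensors of $V$ fixed by one of its powers have slope zero, and the slope decomposition splits the Hodge filtration of $\widetilde B$, so they are Hodge tensors. By counting dimensions we get that every algebraic tensor of $B$ comes from a Hodge tensor. Finally the isomorphisms $V\otimes\K_p\to H^1_p(B)$ respecting these tensors form a torsor under the Mumford--Tate torus of $\widetilde B$. It has a point $\iota_p$, since $\K_p$ has cohomological dimension one.
\end{proof}
\begin{proof}[Proof of Corollary \ref{mt}] Take $B=A_x$, and let $V$ and $\mathcal G$ be as in the ordinary case above. The group $\mathcal G^o$ is reductive and contains the Mumford--Tate group of $\widetilde B$, so it defines a special subvariety $S'$ through $\widetilde B$. We will show that the closure of $S'$ contains the image of $U$. Then the generic Mumford--Tate group $H$ of $S$ is conjugate to a subgroup of $\mathcal G^o$. On the other hand, for $l\neq p$ the connected monodromy group of $S$ over a number field lies in $H\otimes\Q_l$ by \cite{De2}, and by specialisation so does a conjugate of $G_l(A,x)^o$. So $H$ is conjugate to $\mathcal G^o$, as claimed.

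Let $k[[u]]$, where $u$ stands for several variables, be the complete local ring of $U_k$ at $x$, and let $q_{ij}\in1+(u)$ be the Serre--Tate parameters of $A$. Let $\mathfrak S$ be the formal subtorus of the Serre--Tate torus over $\mathbb W(k)$ defined by all the $\Z_p$-linear multiplicative relations among the $q_{ij}$. The polarisation extends over $\mathfrak S$. By \cite{Ka} the de Rham cohomology of the universal deformation has a basis in which the Hodge filtration is constant, the Frobenius is diagonal with entries $1$ and $p$, and the connection is $d+\sum N_{ij}\,d\log q_{ij}$. Here the $N_{ij}$ are elementary matrices which lower the Hodge degree by one.

Let $t$ be the value at $x$ of a crystalline Tate tensor of $A$. It has Hodge degree zero and coordinates in $\Q_p$. Lift $q_{ij}$ to $\widetilde q_{ij}\in\mathbb W(k)[[u]]$ with constant term $1$. The horizontal section $\exp(-\sum N_{ij}\log\widetilde q_{ij})t$ has coordinates in $\mathbb W(k)[[u]][\frac1p]$, because it comes from a section over $U$. Each of its coordinates of Hodge degree $-1$ has the form $\sum c_{ij}\log\widetilde q_{ij}$ with $c_{ij}\in\Q_p$. After multiplying $t$ by a power of $p$ we may assume that $c_{ij}\in\Z_p$ and that this series is divisible by $p^2$. By exponentiating we get $\prod q_{ij}^{c_{ij}}=1$.

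So $\sum N_{ij}\log q_{ij}$ kills all such $t$ on $\mathfrak S$, that is, it takes values in the Lie algebra of $G_p(A,x)$. Hence the period map sends the formal germ of $\mathfrak S_{\mathbb C}$ at the origin into the $\mathcal G^o(\mathbb C)$-orbit of the Hodge filtration of $\widetilde B$. The equations of $S'$ therefore vanish on $\mathfrak S$. Since the map from $\mathrm{Spec}(k[[u]])$ to the Siegel modular variety factors through $\mathfrak S$, the closure of $S'$ contains the image of $U$.
\end{proof}

\end{document}
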